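\documentclass{amsart}

\usepackage{amssymb}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Example}[Theorem]{Example}

\newcommand{\op}{\operatorname}
\newcommand{\oo}{\mathfrak o}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Or}{\operatorname{O}}
\newcommand{\cG}{\mathcal G}

\title[Local densities over dyadic fields]{Symmetric bilinear forms and local densities over arbitrary dyadic fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $F$ be a finite extension of $\mathbb Q_2$ and let $L$ be an integral quadratic lattice over $F$. We give a closed formula for the local density of $L$, with no restriction on the lattice or on the ramification of $F$. This makes Siegel's mass formula explicit over every totally real number field. For general lattices such a formula was previously available when $2$ is unramified.

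The odd part of the density is read off from the multiplicity modules of an involutary algebra attached to $L$. The remaining power of $2$ is found by letting the residue field grow, and is expressed in Beli's invariants of $L$.
\end{abstract}

\maketitle

\section{Introduction and statement of main results}

Let $F$ be a finite extension of $\mathbb Q_2$, with ring of integers $\oo$, prime element $\varpi$, valuation $\ord$ and residue field $k$ of order $q$. Set $e=\ord2$. A {\em lattice} is a free $\oo$-module $L$ of finite rank $n\geq1$, with a non-degenerate symmetric bilinear form $B$ on $FL$. We write $Q(x)=B(x,x)$, and $\Or(L)$ for the isometry group of $L$. If $L$ is integral, meaning that its Gram matrix $S$ has entries in $\oo$, its {\em local density} is
$$
\delta(L)=\lim_{\ell\to\infty}q^{-\ell n(n-1)/2}\,\#\{X\in M_n(\oo/\varpi^\ell)\mid X^TSX\equiv S\bmod\varpi^\ell\}.
$$

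These numbers, and their analogues at odd primes, are the factors in Siegel's mass formula \cite{Siegel}. Let $K$ be a totally real field of degree $g$ and discriminant $D_K$. Let $\Lambda$ be a totally positive definite integral lattice over $K$, of rank $n\geq3$ and determinant ideal $\mathfrak v$. Then, summing over the classes in the genus of $\Lambda$,
\begin{equation}\label{E:Siegel}
\sum_{\Lambda'}\frac1{|\Or(\Lambda')|}=
\Bigl(2\prod_{j=1}^n\frac{\Gamma(j/2)}{\pi^{j/2}}\Bigr)^{g}D_K^{n(n-1)/4}\,\op{N}(\mathfrak v)^{(n+1)/2}\prod_{\mathfrak p}\frac2{\delta(\Lambda_{\mathfrak p})}.
\end{equation}

The densities at odd primes are classical; see \cite{Pall} and \cite{GanYu}. Over $\mathbb Z_2$ they were found by G.~L.~Watson \cite{Watson}, and put in their usual form by J.~H.~Conway and N.~J.~A.~Sloane \cite{ConwaySloane}. S.~Cho \cite{Cho15} settled the case $e=1$, using the smooth models of W.~T.~Gan and J.-K.~Yu \cite{GanYu}. For $e>1$ there are the estimates of H.~Pfeuffer \cite{Pfeuffer}, and exact results for special lattices. These include maximal lattices \cite{Shimura}, lattices of rank at most $3$ over quadratic fields \cite{Korner}, and binary lattices (see the appendix to \cite{Cho20} by T.~Ikeda and H.~Katsurada). Cho \cite{Cho18} has also given a recipe for computing densities case by case over any local field. It depends on a conjecture about the number of points in the special fibre of the smooth model. As far as we know, the problem of finding $\delta(L)$ for all $L$ and all $F$ has remained open. We solve it here.

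The formula has two ingredients. The first is a family of quadratic spaces over $k$, as in \cite{Cho15}. For $s\in\mathbb Z$ define sublattices
\begin{align*}
L^s&=\{x\in L\mid B(x,L)\subseteq\varpi^s\oo\},\\
E_s&=\{x\in L^s\mid Q(x)\in2\varpi^s\oo\},\\
Z_s&=\{x\in E_s\mid B(x,E_s)\subseteq\varpi^{s+1}\oo,\ Q(x)\in2\varpi^{s+1}\oo\}.
\end{align*}
Then $Q_s:=Q/(2\varpi^s)$ induces a non-degenerate quadratic form on $V_s:=E_s/Z_s$. For such a space $V$ set $\zeta(V)=1$ if $V=0$, and otherwise
$$
\zeta(V)=\left\{\begin{array}{ll}
\prod_{i=1}^{r}(1-q^{-2i}),&\mbox{if $\dim V=2r+1$,}\\[3pt]
(1-\epsilon q^{-r})\prod_{i=1}^{r-1}(1-q^{-2i}),&\mbox{if $\dim V=2r$.}
\end{array}\right.
$$
Here $\epsilon=1$ if $V$ is hyperbolic and $\epsilon=-1$ if not. For almost all $s$ we have $\dim V_s\leq1$, and so $\zeta(V_s)=1$.

The second ingredient is due to C.~N.~Beli \cite{Beli03}, \cite{Beli10}. A vector $x\in L$ is a {\em norm generator} if $Q(L)\subseteq Q(x)\oo$. An orthogonal basis $x_1,\dots,x_n$ of $FL$ is a {\em basis of norm generators}, or BONG, of $L$ if $x_1$ is a norm generator of $L$ and $x_2,\dots,x_n$ is a BONG of the projection of $L$ on $x_1^\perp$. Set $a_i=Q(x_i)$ and $R_i=\ord a_i$. The BONG is {\em good} if $R_i\leq R_{i+2}$ for all $i$. Every lattice has a good BONG, and we fix one. For example, an orthogonal basis of $L$ with $R_1\leq\dots\leq R_n$ is a good BONG.

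The quadratic defect of $a\in F^\times$ is measured by $d(a)=\sup_{c\in F^\times}\ord(ac^2-1)$. For $1\leq i<n$ set $r_i=R_{i+1}-R_i$, $d_i=d(-a_ia_{i+1})$ and
\begin{equation}\label{E:alpha}
\alpha_i=\min\Bigl\{\frac{r_i}2+e,\ \min_{j\leq i}(R_{i+1}-R_j+d_j),\ \min_{j\geq i}(R_{j+1}-R_i+d_j)\Bigr\}.
\end{equation}
The $R_i$ and $\alpha_i$ depend only on $L$. We also set $\alpha_0=\alpha_n=\infty$.

Cut $\{1,\dots,n-1\}$ between $i$ and $i+1$ whenever $\alpha_i+\alpha_{i+1}>2e$. We call the resulting intervals the {\em chains} of $L$. A chain $C$ is {\em odd} if $\alpha_i$ is an odd integer for each $i\in C$ and if, when $C=\{i\}$ has only one element, also $\alpha_i+d_i\leq2e$. Define
\begin{align*}
h&=\#\{1\leq i\leq n\mid\alpha_i>2e\}+\#\{\mbox{odd chains}\},\\
N&=\sum_{i=1}^n\Bigl((n+1-i)R_i+\min\{e,\lfloor\alpha_i/2\rfloor\}\Bigr).
\end{align*}

\begin{Theorem}\label{T:density}
Let $L$ be an integral lattice over any finite extension of\/ $\mathbb Q_2$. Then
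$$
\delta(L)=2^h\,q^N\prod_{s\geq0}\zeta(V_s).
$$
\end{Theorem}

We prove this in Section \ref{SS:Proofs}. In Section \ref{SS:Examples} we evaluate the formula in some examples, and compare it with masses over $\mathbb Z[\sqrt2]$.

Orthogonal decompositions of dyadic lattices are far from unique. J.~C.~Murray \cite{Murray} faced the same difficulty for symmetric modules of a finite group in characteristic $2$. His remedy was to work in the involutary endomorphism algebra, to pass to the forms on its multiplicity modules, and to return by lifting self-adjoint idempotents. The algebra of endomorphisms of $L$ whose adjoints also preserve $L$ has a similar structure, and we use his lifting argument in one step of the proof of:

\begin{Theorem}\label{T:odd}
The natural map $\Or(L)\rightarrow\prod_s\Or(V_s)$ is surjective, and its kernel is a pro-$2$ group.
\end{Theorem}

This is proved in Section \ref{SS:Idempotents}. It is close to the descriptions of reductive quotients in \cite{Cho15} and \cite{Cho18}, and it determines $\delta(L)$ up to a power of $2$.

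The main new point is the determination of that power. Let $\oo_m$ be the unramified extension of $\oo$ of degree $m$, with residue field $k_m$, and set $L_m=L\otimes\oo_m$. By \cite[Proposition 3.7]{GanYu}, or \cite[7.1, Theorem 5]{BLR}, there is a smooth affine group scheme $\cG$ over $\oo$, with generic fibre $\Or(FL)$, such that $\cG(\oo_m)=\Or(L_m)$ for all $m$. We never need equations for $\cG$. Its existence, together with Theorem \ref{T:odd}, implies that $\delta(L)$ can be recovered from the leading term of $\delta(L_m)$ as $m\to\infty$. This term can be computed, because over a large residue field almost every basis of a lattice orthogonalizes to a good BONG. The same argument yields:

\begin{Theorem}\label{T:components}
The special fibre of $\cG$ has exactly $2^h$ geometric components, all defined over $k$, and $|\cG(k)|=2^hq^{n(n-1)/2}\prod_s\zeta(V_s)$.
\end{Theorem}

Section \ref{S:General} states the results we need on quadratic defects and on the classification of lattices. Section \ref{S:Adjoints} deals with the involutary algebra. The leading term of the density is found in Section \ref{S:Generic}, and the two parts are combined in Section \ref{S:Densities}.

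Unless stated otherwise $L$ is an integral lattice, and the notation above is in force. We write $[a_1,\dots,a_n]$ for a diagonal quadratic space and $\langle a_1,\dots,a_n\rangle$ for a diagonal lattice. Measures on spaces of matrices are products, over the independent entries, of the Haar measure on $F$ with $\vol(\oo)=1$. Probabilities in a compact group refer to its Haar measure.

\section{Generalities}\label{S:General}

\subsection{Quadratic defects}

For $0\leq\alpha\leq\infty$ set $U(\alpha)=\{t\in\oo^\times\mid d(t)\geq\alpha\}$. We write $(a,b)$ for the Hilbert symbol. The following facts are standard; see \cite[\S63]{OMeara}, \cite{Hsia} and \cite[\S1]{Beli03}.

\begin{Lemma}\label{L:defect}
Let $a,b\in F^\times$.
\begin{itemize}
\item[(i)] $d(a)\in\{0,1,3,\dots,2e-1,2e,\infty\}$ and $d(ab)\geq\min\{d(a),d(b)\}$. Also $d(a)=0$ if and only if\/ $\ord a$ is odd, and $d(a)=\infty$ if and only if $a$ is a square. If\/ $\ord c$ is odd and $0<\ord c<2e$, then $d(1+c)=\ord c$.
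\item[(ii)] The subgroup $U(\alpha)$ has index $q^{\lfloor\alpha/2\rfloor}$ in $\oo^\times$ if $\alpha\leq2e$ is an integer, and index $2q^e$ if $\alpha>2e$.
\item[(iii)] If $d(a)+d(b)>2e$ then $(a,b)=1$. If $a$ is not a square, there is $c\in F^\times$ with $d(c)=2e-d(a)$ and $(a,c)=-1$.
\end{itemize}
\end{Lemma}

If $d(a)<2e$ then the element $c$ in (iii) has even order, so it can be chosen to be a unit.

\subsection{Bases of norm generators}

We use Beli's version of O'Meara's classification of dyadic lattices. Part (a) below is from \cite[\S\S3--4]{Beli03} and part (b) is \cite[Theorem 3.1]{Beli10}.

\begin{Theorem}[Beli]\label{T:Beli}
{\rm(a)} Every lattice has a good BONG. An orthogonal basis with values $a_1,\dots,a_n\in F^\times$ is a good BONG of some lattice if and only if
$$
R_i\leq R_{i+2},\qquad r_i\geq-2e,\qquad r_i+d_i\geq0
$$
for all $i$ for which these terms are defined.

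{\rm(b)} Let $L$ and $L'$ have good BONGs with values $a_1,\dots,a_n$ and $b_1,\dots,b_n$. Let $\alpha_i$ and $\alpha_i'$ be the corresponding numbers \eqref{E:alpha}. Then $L\cong L'$ if and only if $FL\cong FL'$ and
\begin{itemize}
\item[(i)] $\ord a_i=\ord b_i$, for $1\leq i\leq n$;
\item[(ii)] $\alpha_i=\alpha_i'$, for $1\leq i<n$;
\item[(iii)] $d(a_1\cdots a_ib_1\cdots b_i)\geq\alpha_i$, for $1\leq i<n$;
\item[(iv)] $[b_1,\dots,b_{i-1}]$ embeds in $[a_1,\dots,a_i]$, if $1<i<n$ and $\alpha_{i-1}+\alpha_i>2e$.
\end{itemize}
\end{Theorem}

Suppose that the Gram matrix of a basis $v_1,\dots,v_n$ has non-zero leading minors. The {\em orthogonalization} of this basis is $y_1,\dots,y_n$, where $y_i$ is the projection of $v_i$ on $\{v_1,\dots,v_{i-1}\}^\perp$. The next lemma is also in \cite[\S2]{Beli03}. We include its short proof.

\begin{Lemma}\label{L:unique}
Let $y_1,\dots,y_n$ be a BONG of a lattice $M$. Then it is the orthogonalization of a basis of $M$, and it is a BONG of no other lattice.
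\end{Lemma}

\begin{proof}
A norm generator is primitive. So $y_1$, together with lifts of a basis of the projection of $M$ on $y_1^\perp$, is a basis of $M$. The first statement follows by induction.

Let $M'$ have the same BONG. By induction $M$ and $M'$ have the same projection on $y_1^\perp$. So given $v\in M$ there is $c\in F$ with $v':=v+cy_1\in M'$. Now
$$
Q(y_1)c^2+2B(v,y_1)c+Q(v)-Q(v')=0,
$$
and all coefficients of this equation lie in $Q(y_1)\oo$. Hence $c\in\oo$ and $v\in M'$. By symmetry $M=M'$.
\end{proof}

\subsection{The invariants $\alpha_i$}

Set $\rho_i=(R_i+R_{i+1})/2$ and $\gamma_i=\alpha_i-r_i/2$, for $1\leq i<n$. The $\rho_i$ are non-decreasing, as the BONG is good. So \eqref{E:alpha} can be rewritten as
\begin{equation}\label{E:gamma}
\gamma_i=\min\Bigl\{e,\ \min_{1\leq j<n}\bigl(r_j/2+d_j+|\rho_i-\rho_j|\bigr)\Bigr\}.
\end{equation}
We need the following properties; compare \cite[\S2]{Beli10}.

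\begin{Lemma}\label{L:alpha}
Let $1\leq i,j<n$.
\begin{itemize}
\item[(i)] The terms with $d_j\geq2e$ can be omitted from \eqref{E:alpha} and \eqref{E:gamma}.
\item[(ii)] $\gamma_i\leq\gamma_j+|\rho_i-\rho_j|$ and\/ $0\leq\alpha_i\leq r_i+\min\{d_i,\alpha_{i-1},\alpha_{i+1}\}$.
\item[(iii)] If $\alpha_i\ne r_i/2+e$ then $\alpha_i$ is an odd integer. If $\alpha_i\leq2e$ then $\alpha_i$ is an integer.
\end{itemize}
\end{Lemma}

\begin{proof}
If $d_j\geq2e$ then $r_j/2+d_j\geq e$, because $r_j\geq-2e$. This gives (i).

The first inequality in (ii) is immediate from \eqref{E:gamma}. For $j=i\pm1$ we have $|\rho_i-\rho_j|=(r_i+r_j)/2$, and the inequality reads $\alpha_i\leq r_i+\alpha_j$. Also $\alpha_i\leq r_i+d_i$ by definition. Next, $R_{i+1}\geq\min\{R_j,R_{j+1}\}$ for $j\leq i$, and $R_i\leq\max\{R_j,R_{j+1}\}$ for $j\geq i$. So the $j$th term of \eqref{E:alpha} is at least $\min\{d_j,r_j+d_j\}\geq0$. Thus $\alpha_i\geq0$.

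For (iii), suppose that $\gamma_i<e$. Choose $j$ attaining the minimum, as close to $i$ as possible. Then $d_j<2e$. So either $d_j=0$ and $r_j$ is odd, or $d_j$ is odd and $r_j$ is even. In both cases $r_j+d_j$ is odd. By the choice of $j$ we have
$$
\begin{array}{ll}
d_l>R_l-R_j+d_j\geq\alpha_{l-1}\geq0,&\quad\mbox{if $j<l\leq i$,}\\[2pt]
d_l>R_{j+1}-R_{l+1}+d_j\geq\alpha_{l+1}\geq0,&\quad\mbox{if $i\leq l<j$.}
\end{array}
$$
So $r_l$ is even for all these $l$. As $\alpha_i$ is the sum of $r_j+d_j$ and these $r_l$, it is odd.

Finally, suppose that $\alpha_i$ is not an integer. Then $\alpha_i=r_i/2+e$ and $r_i$ is odd. So $d_i=0$ and $\alpha_i\leq r_i$. It follows that $r_i>2e$, and hence $\alpha_i>2e$.
\end{proof}

\section{Adjoints}\label{S:Adjoints}

Let $\sigma$ be the adjoint of $B$ on $\op{End}_F(FL)$, and set
$$
A=\{a\in\op{End}_F(FL)\mid aL\subseteq L\mbox{ and }a^\sigma L\subseteq L\}.
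$$
Then $(A,\sigma)$ is an involutary $\oo$-algebra, and $\Or(L)=\{a\in A\mid a^\sigma a=1\}$.

\subsection{Multiplicity modules}

Each $L^s$ is an $A$-module, as $B(ax,L)=B(x,a^\sigma L)$. Moreover $\varpi L^s\subseteq L^{s+1}\subseteq L^s$. So $A$ acts on the $k$-space
$$
P_s=L^s/(L^{s+1}+\varpi L^{s-1}).
$$
For $x,y\in L^s$, define $\theta_{x,y}\in\op{End}_F(FL)$ by $\theta_{x,y}(v)=\varpi^{-s}B(v,y)x$.

\begin{Lemma}\label{L:multiplicity}
\begin{itemize}
\item[(i)] $\varpi^{-s}B$ induces a non-degenerate symmetric form $B_s$ on $P_s$, and $\sigma$ induces the adjoint of $B_s$.
\item[(ii)] $L/\varpi L$ has a finite filtration by $A$-submodules whose factors are the $P_s$.
\item[(iii)] If $x,y\in L^s$ then $\theta_{x,y}\in A$, and $\theta_{x,y}$ annihilates $P_t$ for all $t\ne s$.
\end{itemize}
\end{Lemma}

\begin{proof}
Take a Jordan splitting $L=J_0\perp J_1\perp\cdots$, where $\varpi^{-t}B$ is unimodular on $J_t$ or $J_t=0$. Then $L^s=\bigoplus_t\varpi^{\max\{0,s-t\}}J_t$. Replacing the summand $J_s$ by $\varpi J_s$ gives $L^{s+1}+\varpi L^{s-1}$. So $P_s\cong J_s/\varpi J_s$, which proves (i). It also shows that the natural map $P_s\rightarrow(L^s+\varpi L)/(L^{s+1}+\varpi L)$ is bijective, which proves (ii).

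Both $\theta_{x,y}$ and its adjoint $\theta_{y,x}$ preserve $L$. Let $v\in L^t$. If $t<s$ then $\theta_{x,y}(v)\in L^s\subseteq L^{t+1}$. If $t>s$ then $\theta_{x,y}(v)\in\varpi^{t-s}L^s\subseteq\varpi L^{t-1}$. This proves (iii).
\end{proof}

By (i) and (iii), $A$ maps onto $\prod_s\op{End}_k(P_s)$. By (ii), the kernel consists of topologically nilpotent elements. So the non-zero $P_s$ are the irreducible $A$-modules. They are the multiplicity modules of $A$, in the language of \cite[2.2]{Murray}.

\subsection{Even vectors}

Let $W_s$ be the image of $E_s$ in $P_s$. Then $B_s$ induces a non-degenerate symplectic form on $X_s:=W_s/(W_s\cap W_s^\perp)$. Note that $X_s$ is the quotient of $V_s$ by the radical of the polar form of $Q_s$.

On this radical $Q_s$ is injective and Frobenius-semilinear. As $k$ is perfect, the radical has dimension at most $1$. If $g\in\Or(V_s)$ is trivial on $X_s$ and $v\in V_s$, then $gv-v$ lies in the radical and $Q_s(gv-v)=0$. So $g=1$. Thus $\Or(V_s)$ embeds in $\op{Sp}(X_s)$.

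In characteristic $2$ the map $x\mapsto B(x,x)$ is additive, and in \cite[Lemma 2.4]{Murray} this produces a trivial quotient module and a trivial submodule. The analogue for lattices is:

\begin{Lemma}\label{L:trivial}
$\Or(L)$ acts trivially on $P_s/W_s$ and on $W_s^\perp$.
\end{Lemma}

\begin{proof}
Let $g\in\Or(L)$ and $x\in L^s$. Then $Q(gx-x)=2Q(x)-2B(gx,x)\in2\varpi^s\oo$. So $gx-x\in E_s$. This is the first statement. The second follows, as $B_s$ identifies $W_s^\perp$ with the dual of $P_s/W_s$.
\end{proof}

\subsection{Idempotents and Theorem \ref{T:odd}}\label{SS:Idempotents}

We lift idempotents as in \cite[Lemma 2.3]{Murray}, which extends a lemma of Landrock and Manz \cite{LandrockManz}. The lift of $a$ is built from $aa^\sigma$, so its image stays inside that of $a$.

\begin{Lemma}\label{L:lifting}
Let $Y$ be a subspace of $W_s$ on which $B_s$ is non-degenerate. Then $A$ has a $\sigma$-invariant idempotent $f$ such that $fL\subseteq E_s$, the map $E_s\rightarrow P_s$ induces $fL/\varpi fL\cong Y$, and $fP_t=0$ for $t\ne s$.
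\end{Lemma}

\begin{proof}
Lift a pair of dual bases of $Y$ to vectors $u_i,w_i\in E_s$, and set $a=\sum_i\theta_{u_i,w_i}$. Then $a\in A$ and $aL\subseteq E_s$. Moreover $a$ acts on $P_s$ as the orthogonal projection onto $Y$, and it annihilates the other $P_t$.

In each finite ring $A/\varpi^\ell A$ the sequence $(aa^\sigma)^{j!}$ is eventually constant and idempotent. So it converges to an idempotent $f\in aA$, and $f^\sigma=f$. This $f$ acts on every $P_t$ in the same way as $a$. Now $fL\subseteq aL\subseteq E_s$. In particular $fL=fL^s$, and so $fL$ maps onto $fP_s=Y$. Finally $fL$ has rank $\sum_t\dim fP_t=\dim Y$, by Lemma \ref{L:multiplicity}(ii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:odd}]
An element of the kernel is trivial on each $X_s$. By Lemma \ref{L:trivial} it is then unipotent on each $P_s$, and hence on $L/\varpi L$. So the image of the kernel in $\op{GL}(L/\varpi L)$ is a $2$-group. It follows that the kernel is pro-$2$.

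For surjectivity, fix $s$. It is enough to induce all of $\Or(V_s)$ by isometries of $L$ which are trivial on $P_t$ for $t\ne s$. For these are trivial on $X_t$, and therefore on $V_t$.

Suppose that $\dim V_s$ is even, so that $V_s=X_s$. Apply Lemma \ref{L:lifting} to a complement $Y$ of $W_s\cap W_s^\perp$ in $W_s$. Then $L=fL\perp(1-f)L$. Also $(fL,Q_s)$ is a quadratic $\oo$-module with unimodular polar form, and its reduction is $V_s$. Its orthogonal group is smooth. So each element of $\Or(V_s)$ lifts to $\Or(fL)$, by Hensel's lemma. Extend the lift by the identity on $(1-f)L$. The result is an isometry $g$ with $g-1\in Af$, and so $g$ is trivial on the other $P_t$.

Suppose that $\dim V_s$ is odd. Then $Q_s$ takes every value in $k$ on the radical of $V_s$. So given $\bar x\in X_s$ and $\lambda\in k^\times$, we can lift $\bar x$ to $x\in E_s$ such that $Q_s(x)$ reduces to $\lambda^{-1}$. The reflection $1-Q_s(x)^{-1}\theta_{x,x}$ lies in $\Or(L)$ and is trivial on the other $P_t$, by Lemma \ref{L:multiplicity}(iii). On $X_s$ it induces the transvection $v\mapsto v+\lambda B_s(v,\bar x)\bar x$. These transvections generate $\op{Sp}(X_s)$. As $\Or(V_s)$ embeds in $\op{Sp}(X_s)$, the proof is complete.
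\end{proof}

\section{Generic bases}\label{S:Generic}

In this section we assume that $q>n(n+2)$. The constants implied by $O(q^{-1})$ depend only on $n$. Our goal is:

\begin{Proposition}\label{P:leading}
$2^hq^N/\delta(L)=1+O(q^{-1})$.
\end{Proposition}

\subsection{Most bases give good BONGs}

Regard the $i$th leading minor of $X^TSX$ as a polynomial $\Delta_i$ in the entries of $X$. It is non-zero and has degree $2i$. Let $D_i$ be the least order of a coefficient of $\Delta_i$, and set $D_0=0$. Then the Gram determinant of any $i$ vectors of $L$ has order at least $D_i$.

We identify the bases of $L$ with the matrices $X\in\op{GL}_n(\oo)$. Call $X$ {\em generic} if $\ord\Delta_i(X)=D_i$ for all $i$.

\begin{Lemma}\label{L:generic}
The generic bases form a subset of $M_n(\oo)$ of volume $1+O(q^{-1})$. A basis is generic if and only if its orthogonalization exists and is a good BONG of $L$.
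\end{Lemma}

\begin{proof}
The polynomial $\det X\cdot\prod_i\varpi^{-D_i}\Delta_i(X)$ has degree $n(n+2)$, and its reduction modulo $\varpi$ is non-zero. So it vanishes on a proportion at most $n(n+2)/q$ of $M_n(k)$. This proves the first statement, and shows that generic bases exist.

Let $v_1,\dots,v_n$ be generic, with orthogonalization $y_1,\dots,y_n$. Then $Q(y_i)$ has order $R_i':=D_i-D_{i-1}$. Let $p_i$ be the projection on $\{v_1,\dots,v_{i-1}\}^\perp$. Appending $j$ vectors of $L$ to $v_1,\dots,v_{i-1}$, we see that the Gram determinant of any $j$ vectors of $p_iL$ has order at least $R_i'+\dots+R_{i+j-1}'$. The case $j=1$ says that $y_i$ is a norm generator of $p_iL$. So $y_1,\dots,y_n$ is a BONG.

For $i\leq n-2$ let $M=p_i(\oo v_i+\oo v_{i+1}+\oo v_{i+2})$. Its determinant has order $R_i'+R_{i+1}'+R_{i+2}'$. Every lattice is an orthogonal sum of lattices of rank at most $2$ \cite[\S91C]{OMeara}. So $M=\oo w\perp M'$ for some $w$ and $M'$. The cases $j=1,2$ give $\ord Q(w)\geq R_i'$ and $\ord\det M'\geq R_i'+R_{i+1}'$. Therefore
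$$
R_i'\leq\ord Q(w)\leq R_{i+2}',
$$
and the BONG is good.

Theorem \ref{T:Beli}(b) now shows that the values of every good BONG of $L$ have orders $R_i=D_i-D_{i-1}$. This gives the converse.
\end{proof}

For $t=(t_1,\dots,t_n)\in(\oo^\times)^n$, set $t_0=1$ and
\begin{equation}\label{E:b}
b_i=a_it_i/t_{i-1},\qquad\mbox{for $1\leq i\leq n$.}
\end{equation}
Let $T$ be the set of all $t$ such that $b_1,\dots,b_n$ are the values of a good BONG of some lattice isometric to $L$.

\begin{Lemma}\label{L:volume}
$\delta(L)^{-1}=(1+O(q^{-1}))\,q^{-\sum_i(n+1-i)R_i}\op{Prob}(t\in T)$.
\end{Lemma}

\begin{proof}
The map $\phi(X)=X^TSX$ is a submersion from $\op{GL}_n(F)$ to the symmetric matrices. So $\Omega=\phi(\op{GL}_n(\oo))$ is open. The measure on $\Omega$, and the image under $\phi$ of the measure on $\op{GL}_n(\oo)$, are both invariant under the transitive action of $\op{GL}_n(\oo)$. So the second is a constant multiple of the first. For large $\ell$, each $X\in M_n(\oo)$ with $\phi(X)\equiv S\bmod\varpi^\ell$ is invertible. Evaluating both measures on the residue class of $S$ then shows that the constant is $\delta(L)$.

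Let $\Omega_0\subseteq\Omega$ consist of the Gram matrices of the generic bases. Whether $X$ is generic depends only on $\phi(X)$. So Lemma \ref{L:generic} gives
$$
\delta(L)\vol(\Omega_0)=1+O(q^{-1}).
$$

A symmetric matrix with non-zero leading minors is uniquely $u^T\op{diag}(b)u$, with $b\in(F^\times)^n$ and $u$ upper unitriangular over $F$. In these coordinates the measure is $\prod_i|b_i|^{n-i}\,db\,du$. Fix $b$, and let $y_1,\dots,y_n$ be an orthogonal basis with $Q(y_i)=b_i$. The bases with this orthogonalization are given by $v_j=\sum_iu_{ij}y_i$. Let $M_u$ be the lattice spanned by the $v_j$.

By Lemma \ref{L:generic}, $u^T\op{diag}(b)u$ lies in $\Omega_0$ exactly when $M_u\cong L$ and $y_1,\dots,y_n$ is a good BONG of $M_u$. By Lemma \ref{L:unique}, such $u$ exist if and only if $b$ has the form \eqref{E:b} with $t\in T$, and then they all give the same lattice. So they form one coset of the group of integral unitriangular matrices, which has volume $1$.

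Finally, $t\mapsto(t_i/t_{i-1})_i$ is an automorphism of the compact group $(\oo^\times)^n$. Hence
$$
\vol(\Omega_0)=q^{-\sum_i(n-i)R_i}\,q^{-\sum_iR_i}\,(1-q^{-1})^n\op{Prob}(t\in T).
$$
The lemma follows.
\end{proof}

\subsection{Chains and Hilbert symbols}

Set $T_0=U(\alpha_1)\times\dots\times U(\alpha_n)$. For an interval $C\subseteq\{1,\dots,n-1\}$ define
$$
H_C(t)=\prod_{j\in C}(t_j,-a_ja_{j+1})\prod_{\{j,j+1\}\subseteq C}(t_j,t_{j+1}).
$$
Let $T_1$ be the set of $t\in T_0$ such that $H_C(t)=1$ for every chain $C$.

\begin{Lemma}\label{L:T}
$T\subseteq T_1$, and $T_1\setminus T$ has probability at most $n/q$ in $T_0$.
\end{Lemma}

\begin{proof}
We go through Theorem \ref{T:Beli}, with the $b_i$ as in \eqref{E:b}. Condition (i) always holds. Set $c_i=a_1\cdots a_i$ and $c_0=1$, so that $b_1\cdots b_i=t_ic_i$. Then (iii), together with the equality of the determinants modulo squares, says precisely that $t\in T_0$. Assume this from now on.

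{\em Existence of the lattice.} Set $d_j'=d(-b_jb_{j+1})=d(-a_ja_{j+1}t_{j+1}/t_{j-1})$. By Lemma \ref{L:alpha}(ii),
\begin{equation}\label{E:d'}
r_j+d_j'\geq r_j+\min\{d_j,\alpha_{j-1},\alpha_{j+1}\}\geq\alpha_j\geq0.
\end{equation}
So $b_1,\dots,b_n$ are the values of a good BONG of a lattice $L'$.

{\em Condition {\rm(iv)} and the isometry of the spaces.} The Hasse invariant of $[a_1,\dots,a_i]$ is
$$
\prod_{j<i}(c_j,a_{j+1})=\prod_{j<i}(c_j,-c_{j+1}).
$$
Now $[b_1,\dots,b_{i-1}]$ embeds in $[a_1,\dots,a_i]$ if and only if the latter is isometric to $[b_1,\dots,b_{i-1},a_i/t_{i-1}]$. These two spaces have the same determinant. The Hasse invariant of the second is obtained by replacing $c_j$ with $t_jc_j$ for $j<i$. So the quotient of the two invariants is
$$
\prod_{j=1}^{i-1}(t_j,-c_{j-1}c_{j+1})\prod_{j=1}^{i-2}(t_j,t_{j+1})=H_{\{1,\dots,i-1\}}(t).
$$
As $t_n$ is a square, the case $i=n$ also decides whether $FL\cong FL'$. So (iv) and $FL\cong FL'$ together say that $H_{\{1,\dots,j\}}(t)=1$ whenever $j$ is the last element of a chain. For such $j<n-1$ we have $(t_j,t_{j+1})=1$, by Lemma \ref{L:defect}(iii). So these conditions are equivalent to $t\in T_1$.

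{\em Condition {\rm(ii)}.} It remains to show that this fails with probability at most $n/q$. By \eqref{E:d'} and Lemma \ref{L:alpha}(ii),
$$
r_j/2+d_j'+|\rho_i-\rho_j|\geq\gamma_j+|\rho_i-\rho_j|\geq\gamma_i.
$$
So $\alpha_i'\geq\alpha_i$ for all $i$. By Lemma \ref{L:alpha}(i), equality holds throughout unless $d_j'>d_j$ for some $j$ with $d_j<2e$.

Fix $j$ with $d_j<2e$. If $d_j=0$ then $d_j'=0$. Otherwise $d_j$ is odd, and $d_j'>d_j$ means that $t_{j+1}/t_{j-1}$ lies in one specified non-trivial coset of $U(d_j+1)$. Now $t_{j+1}/t_{j-1}$ is uniformly distributed in $U(\mu)$, where $\mu=\min\{\alpha_{j-1},\alpha_{j+1}\}$. If $\mu>d_j$, then $U(\mu)$ does not meet that coset. If $\mu\leq d_j$, then $U(d_j+1)$ has index at least $q$ in $U(\mu)$. So $d_j'>d_j$ has probability at most $1/q$.
\end{proof}

\begin{Lemma}\label{L:chains}
Let $C$ be a chain. If $C$ is not odd then $H_C=1$ on $T_0$. If $C$ is odd then $H_C(t)=1$ with probability $\frac12+O(q^{-1})$ in $T_0$.
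\end{Lemma}

\begin{proof}
Suppose first that $\alpha_j\leq2e$ is an even integer, for some $j\in C$. Then $C$ is not odd. By Lemma \ref{L:alpha} we have $\alpha_j=r_j/2+e$, so $r_j$ is even, and
$$
\min\{d_j,\alpha_{j-1},\alpha_{j+1}\}\geq\alpha_j-r_j=2e-\alpha_j.
$$
Let $c$ be one of $-a_ja_{j+1}$, $t_{j-1}$ and $t_{j+1}$. Then $d(t_j)\geq\alpha_j$ and $d(c)\geq2e-\alpha_j$. Both defects are positive, since $t_j$ and $c$ have even order. If both inequalities were equalities, we would have two positive even defects with sum $2e$. This is impossible, by Lemma \ref{L:defect}(i). So $d(t_j)+d(c)>2e$ and $(t_j,c)=1$. Moreover, a neighbour $l$ of $j$ in $C$ has $\alpha_l=2e-\alpha_j$, which is again even. So the argument applies to every element of $C$, and $H_C=1$.

Suppose next that $C=\{j\}$ and $\alpha_j+d_j>2e$. Then $C$ is not odd, and $H_C=1$ by Lemma \ref{L:defect}(iii).

In all other cases $\alpha_j\leq2e$ for each $j\in C$, and $C$ is odd by Lemma \ref{L:alpha}(iii). Let $j$ be the least element of $C$. If $C=\{j\}$, then $H_C$ is a character of $U(\alpha_j)$. It is non-trivial by Lemma \ref{L:defect}(iii), as $2e-d_j\geq\alpha_j\geq1$. So the probability is $\frac12$.

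If $j+1\in C$, fix all coordinates other than $t_j$. Then $H_C$ is a constant times the character $t_j\mapsto(t_j,-a_ja_{j+1}t_{j+1})$ of $U(\alpha_j)$. The $t_{j+1}$ for which this character is trivial form at most one coset of
$$
U'=\{u\in U(\alpha_{j+1})\mid(v,u)=1\mbox{ for all }v\in U(\alpha_j)\}.
$$
As $2e-\alpha_{j+1}\geq\alpha_j\geq1$, Lemma \ref{L:defect}(iii) shows that $U'$ has no element of defect $\alpha_{j+1}$. So $U'\subseteq U(\alpha_{j+1}+1)$, which has index $q$ in $U(\alpha_{j+1})$. Thus the character is non-trivial with probability at least $1-1/q$, and the result follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P:leading}]
Let $\kappa$ be the number of odd chains. By Lemmas \ref{L:defect}(ii) and \ref{L:alpha}(iii), the index of $T_0$ in $(\oo^\times)^n$ is
$$
2^{h-\kappa}\,q^{\sum_{i=1}^n\min\{e,\lfloor\alpha_i/2\rfloor\}}.
$$
Different chains involve disjoint sets of coordinates. So $T$ has probability $2^{-\kappa}+O(q^{-1})$ in $T_0$, by Lemmas \ref{L:T} and \ref{L:chains}. Now apply Lemma \ref{L:volume}.
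\end{proof}

\section{Local densities}\label{S:Densities}

We now drop the assumption on $q$.

\subsection{Unramified extensions}

\begin{Lemma}\label{L:basechange}
The integers $h$, $N$ and $\dim V_s$ are the same for $L_m$ as for $L$.
\end{Lemma}

\begin{proof}
The ideal generated by the values of $Q$ on a lattice is generated by the $Q(v_i)$ and $2B(v_i,v_j)$, for any basis $v_i$. So a norm generator remains one over $\oo_m$, and our good BONG of $L$ is a good BONG of $L_m$. By Lemma \ref{L:defect}(i), the numbers $\min\{d_j,2e\}$ do not change. Hence neither do the $\alpha_i$, by Lemma \ref{L:alpha}(i). If $\alpha_i$ is odd, the condition $\alpha_i+d_i\leq2e$ depends only on $\min\{d_i,2e\}$. So $h$ and $N$ do not change.

Clearly $(L_m)^s=L^s\otimes\oo_m$. Let $\eta_1,\dots,\eta_m$ be an $\oo$-basis of $\oo_m$. Reducing modulo $\varpi$, we see that $\eta_1^2,\dots,\eta_m^2$ is also a basis. For $v_1,\dots,v_m\in L^s$ we have
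$$
Q\Bigl(\sum_l\eta_lv_l\Bigr)\equiv\sum_l\eta_l^2Q(v_l)\pmod{2\varpi^s\oo_m}.
$$
It follows that $E_s(L_m)=E_s\otimes\oo_m$. Now $\dim V_s$ is the rank of the polar form on $E_s/\varpi E_s$, increased by $1$ if $Q_s$ is non-zero on its radical. This is unaffected by extending $k$.
\end{proof}

\subsection{Theorems \ref{T:density} and \ref{T:components}}\label{SS:Proofs}

Let $G^0$ be the identity component of the special fibre of $\cG$, and let $\Phi$ be the group of components. Set
$$
z_m=q^{-mn(n-1)/2}\,|G^0(k_m)|.
$$
The group $G^0$ is an extension of a connected reductive group by a connected unipotent group. So the order formula for finite reductive groups gives
\begin{equation}\label{E:z}
\lim_{m\to\infty}z_m=1\qquad\mbox{and}\qquad z_m=u_m\,q^{-mD},
\end{equation}
where $u_m$ is the odd part of $|G^0(k_m)|$ and the integer $D$ is independent of $m$.

\begin{Lemma}\label{L:smooth}
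There is an integer $\nu$ such that $\delta(L_m)=|\Phi(k_m)|\,q^{m\nu}z_m$, for all $m\geq1$.
\end{Lemma}

\begin{proof}
This is the argument of \cite[\S3]{GanYu}. The map $\phi(X)=X^TSX$ is smooth along its fibre $\Or(FL)$ over $S$. The quotient of the standard volume forms on its source and target is a volume form $\omega$ on $\Or(FL)$, defined over $F$. Integration along the fibres gives $\delta(L_m)=\int_{\Or(L_m)}|\omega|$. Left translation by an isometry preserves $\omega$ up to sign.

Let $\omega_0$ generate the left invariant volume forms on $\cG$ over $\oo$. At the identity $\omega=c\,\omega_0$, for some $c\in F^\times$. Set $\nu=-\ord c$. Then $|\omega|=q^{m\nu}|\omega_0|$ on $\Or(L_m)=\cG(\oo_m)$. As $\cG$ is smooth, this group has $|\omega_0|$-volume $q^{-mn(n-1)/2}|\cG(k_m)|$, by \cite[Theorem 2.2.5]{Weil}. Finally $|\cG(k_m)|=|\Phi(k_m)|\,|G^0(k_m)|$, by Lang's theorem.
\end{proof}

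\begin{proof}[Proof of Theorems \ref{T:density} and \ref{T:components}]
Proposition \ref{P:leading} applies to $L_m$ for large $m$. Combining it with Lemmas \ref{L:basechange} and \ref{L:smooth} and with \eqref{E:z}, we get
$$
\lim_{m\to\infty}|\Phi(k_m)|\,q^{m(\nu-N)}=2^h.
$$
The positive integers $|\Phi(k_m)|$ are periodic in $m$. So $\nu=N$, and $|\Phi(k_m)|=2^h$ for every $m\geq1$. This proves the statement about components. It also gives
\begin{equation}\label{E:almost}
\delta(L)=2^hq^Nz_1\qquad\mbox{and}\qquad|\cG(k)|=2^hq^{n(n-1)/2}z_1.
\end{equation}

Let $z_m'=\prod_s\zeta(V_s(L_m))$, where $\zeta$ is taken over $k_m$. The dimensions of these spaces do not depend on $m$. So the orders of the finite orthogonal groups give
$$
\lim_{m\to\infty}z_m'=1\qquad\mbox{and}\qquad z_m'=u_m'\,q^{-mD'},
$$
where $u_m'$ is the odd part of $\prod_s|\Or(V_s(L_m))|$ and $D'$ is independent of $m$.

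Both $\cG(k_m)$ and $\prod_s\Or(V_s(L_m))$ are quotients of $\Or(L_m)$ by pro-$2$ subgroups. For the first this holds by smoothness, and for the second by Theorem \ref{T:odd}. So their orders have the same odd part. As $|\Phi(k_m)|=2^h$, this says that $u_m=u_m'$. Hence $z_m/z_m'=q^{m(D'-D)}$. The left side tends to $1$, so $D=D'$. In particular $z_1=\prod_s\zeta(V_s)$, and both theorems follow from \eqref{E:almost}.
\end{proof}

\subsection{Examples}\label{SS:Examples}

We give three examples. The last two also serve as checks on the formula.

\begin{Example}
Let $L=\langle1,a\rangle$, with $r=\ord a\geq0$ and $d=d(-a)$. Then $\alpha_1=\min\{r/2+e,r+d\}$, and every $V_s$ has dimension at most $1$. So
$$
\delta(L)=\left\{\begin{array}{ll}
4q^{r+e+(r+d-1)/2},&\quad\mbox{if $r+2d\leq2e$,}\\[2pt]
2q^{r+e+\lfloor(r+2e)/4\rfloor},&\quad\mbox{if $r\leq2e<r+2d$,}\\[2pt]
4q^{r+2e},&\quad\mbox{if $r>2e$.}
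\end{array}\right.
$$
\end{Example}

\begin{Example}
Let $L=\langle1,\dots,1\rangle$ and suppose that $e$ is even. As $d(-1)\geq e$, we have $\alpha_i=e$ for $1\leq i<n$. So there is no odd chain. The space $W_0$ consists of the vectors in $k^n$ with coordinate sum $0$. Also $\varpi^{e/2}x_1$ gives a non-zero vector in the radical of $V_0$. Therefore
$$
\delta(L)=2q^{(n+1)e/2}\prod_{i=1}^{\lfloor(n-1)/2\rfloor}(1-q^{-2i}).
$$
Over $\mathbb Q_2(\sqrt2)$ this is $24$ for $n=3$ and $48$ for $n=4$. Then \eqref{E:Siegel} gives the masses $1/48$ and $1/384$ for the sums of three and four squares over $\mathbb Z[\sqrt2]$. These equal $1/(2^nn!)$, so both genera have one class.
\end{Example}

\begin{Example}
Let $K=\mathbb Q(\sqrt2)$, $\varpi=2+\sqrt2$ and $\Lambda=\langle1,1,1,\varpi\rangle$. At the dyadic prime $q=e=2$, the $R_i$ are $0,0,0,1$ and $\alpha_1=\alpha_2=\alpha_3=1$. There is one chain, and it is odd. So $h=2$ and $N=3$. Moreover $\dim V_0=3$, and the other $V_s$ have dimension at most $1$. Hence the dyadic density is $2^2\cdot2^3\cdot\frac34=24$.

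The odd primes contribute $\frac34\zeta_{K'}(2)$ to \eqref{E:Siegel}, where $\zeta_{K'}$ is the Dedekind zeta function of $K'=K(\sqrt\varpi)$. This field has discriminant $2^{11}$, and $\zeta_{K'}(-1)=\frac56$. So $\zeta_{K'}(2)=\frac56\cdot2^{-25/2}\pi^8$, and the mass is
$$
\pi^{-8}\cdot8^3\cdot2^{5/2}\cdot\frac2{24}\cdot\frac34\,\zeta_{K'}(2)=\frac5{192}.
$$
On the other hand, Theorem \ref{T:Beli} and Hilbert reciprocity show that the genus of $\Lambda$ contains
$$
\Lambda'=\langle1,\varpi\rangle\perp\begin{pmatrix}\varpi&1+\sqrt2\\1+\sqrt2&\varpi\end{pmatrix}.
$$
The binary summand is the ring of integers of the $8$th cyclotomic field, with $\varpi$ times its relative norm. So $|\Or(\Lambda')|=2\cdot2\cdot16=64$, while $|\Or(\Lambda)|=96$. Since $\frac1{96}+\frac1{64}=\frac5{192}$, these two classes account exactly for the mass.
\end{Example}

\end{document}
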